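\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}{Claim}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\title{A rainbow version of Tur\'an's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tur\'an's Theorem determines the largest number $\ex(n,K_r)$ of edges in an $n$-vertex graph without a $K_r$. Aharoni, DeVos, Gonz\'alez Hermosillo de la Maza, Montejano and \v{S}\'amal found that its rainbow form is false for triangles, determined the correct density in that case, and asked what happens for larger cliques. We show that the triangle is the only exception. For every $r\ge4$ and every $n$, if each of $\binom r2$ graphs on the same $n$ vertices has more than $\ex(n,K_r)$ edges, then one edge can be chosen from each graph so that the chosen edges form a $K_r$. The bound is exact. This also answers a question of Falgas-Ravry, Markstr\"om and R\"aty.
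\end{abstract}

\section{Introduction}

All graphs in this paper are finite and simple. We write $K_r$ for the complete graph on $r$ vertices, and $\ex(n,K_r)$ for the number of edges of the \emph{Tur\'an graph}, the complete $(r-1)$-partite graph on $n$ vertices whose parts are as equal as possible. Our subject is the following extension of Mantel's Theorem.

\begin{theorem}[Tur\'an \cite{Turan}]
Every graph with $n$ vertices and more than $\ex(n,K_r)$ edges contains a $K_r$.
\end{theorem}

The Tur\'an graph has no $K_r$, so the bound cannot be lowered.

Now let $G_1,\dots,G_k$, where $k=\binom r2$, be graphs on one vertex set, and regard the edges of $G_c$ as having colour $c$. A \emph{rainbow $K_r$} is a choice of one edge from each $G_c$ such that the chosen edges form a $K_r$. Does a rainbow $K_r$ exist as soon as every colour exceeds the Tur\'an bound? For triangles it need not, and the correct density is irrational.

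\begin{theorem}[Aharoni, DeVos, Gonz\'alez Hermosillo de la Maza, Montejano and \v{S}\'amal \cite{ADGMS}]\label{triangle}
Three graphs on the same $n$ vertices, each with more than $\frac{26-2\sqrt7}{81}n^2\approx0.2557n^2$ edges, have a rainbow triangle. The constant is best possible.
\end{theorem}

The same authors asked for the corresponding constant $\delta_r$ for each $r$ \cite[Problem 1.4]{ADGMS}. We determine the threshold exactly, for all larger cliques and all numbers of vertices.

\begin{theorem}\label{main}
Let $r\ge4$ and let $G_1,\dots,G_{\binom r2}$ be graphs on the same $n$ vertices. If $|E(G_c)|>\ex(n,K_r)$ for every $c$, then there is a rainbow $K_r$.
\end{theorem}

Taking every $G_c$ to be the same Tur\'an graph shows that the theorem is sharp for every $n$. In particular, the threshold constant is $\delta_r=\frac{r-2}{2(r-1)}$ for all $r\ge4$. Together with Theorem~\ref{triangle}, this settles the problem for every clique.

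Falgas-Ravry, Markstr\"om and R\"aty \cite{FMR} extended Theorem~\ref{triangle} by finding all triples of densities that force a rainbow triangle. They asked whether the Tur\'an graph gives the right value of $\delta_r$ for any $r\geq4$. The clique problem is also recorded as open in \cite{IKLS,survey}. Analogous questions for paths and other trees are treated in \cite{AGPR,BG,IKLS}, and Diwan and Mubayi \cite{DM} studied cliques with a prescribed pattern of two colours.

The closest earlier result for $r\ge4$ is due to Keevash, Saks, Sudakov and Verstra\"ete \cite{KSSV}, who maximized the \emph{total} number of edges for large $n$. Their theorem gives the conclusion of Theorem~\ref{main} when at least $(r^2-1)/2$ graphs are available. With $k=\binom r2$ graphs it requires more than $(1-\frac1k)\binom n2$ edges in each, and to our knowledge this was the best bound known. The total alone can give no more, since $k-1$ of the graphs may be complete and the last one empty.

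Our proof borrows several ideas. As in \cite{KSSV}, we build a clique one vertex at a time and colour it at the end using Hall's Theorem. As in \cite[Lemma 2.3]{ADGMS}, we replace the bounds on individual colours by a family of linear conditions that is better suited to induction. We also use the vertex weights of Motzkin and Straus \cite{MS} and the clique-counting argument of Moon and Moser \cite{MM}. The main new step is the choice of the first few vertices, which ensures that no small set of colours is nearly absent from the final clique. All numerical checks can be done by hand.

We have not characterized the extremal families, nor treated unequal densities. This leaves two problems.

\begin{problem}
Let $n\ge r\ge4$. If $\binom r2$ graphs on the same $n$ vertices each have $\ex(n,K_r)$ edges and there is no rainbow $K_r$, must they all be the same Tur\'an graph?
\end{problem}

\begin{problem}
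For $r\ge4$, which vectors of $\binom r2$ edge densities force a rainbow $K_r$?
\end{problem}

\section{Proof}

Fix graphs as in Theorem~\ref{main}, with vertex set $V$, and put $q=r-1$ and $k=\binom r2$. For $u,v\in V$ let
\[
M(uv)=\{c\in[k]: uv\notin E(G_c)\},\qquad m(uv)=|M(uv)|.
\]
We allow \emph{loops} $vv$, for which $M(vv)=[k]$. A pair $e$ \emph{misses} a set $I$ of colours if $I\subseteq M(e)$, and \emph{meets} $I$ otherwise. We write $\kappa(e,f)=|M(e)\cap M(f)|$. In a sequence of vertices with repetitions, pairs and their disjointness refer to positions. Hall's Theorem, applied to the colours and the pairs, gives the following.

\begin{observation}\label{hall}
A sequence of $r$ vertices spans a rainbow $K_r$ if and only if, for $1\le t\le k$, every set of $t$ colours is missed by at most $k-t$ of its pairs (equivalently, is met by at least $t$ of them).
\end{observation}

For $\lambda\in\mathbb R^k$ put $\lambda(I)=\sum_{c\in I}\lambda_c$, and let $\|\lambda\|$ be the Euclidean norm. For each $r$ we shall choose a nonempty compact set $\Lambda$ of nonnegative vectors with coordinate sum $q$. Given $\Lambda$, define
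\[
\omega(t)=\min\{\lambda(I):\lambda\in\Lambda,\ |I|=t\},\qquad
\omega(uv)=\omega(m(uv)),\qquad \omega(S,v)=\sum_{u\in S}\omega(uv).
\]
The function $\omega(t)$ is nondecreasing and $\omega(k)=q$. Our first lemma replaces the usual passage to a subgraph of large minimum degree. Put $\sigma=q$ if $q\le7$, and $\sigma=3q/4$ if $q\ge8$.

\begin{lemma}\label{reduce}
There is a probability distribution on $V$, with support $U$, such that the following hold when $u,v$ are drawn from it independently.
\begin{enumerate}[(i)]
\item $\E[\lambda(M(uv))\mathbf 1_{u\ne v}]+\sigma\,\Prob(u=v)<1$ for every $\lambda\in\Lambda$.
\item For every $S\subseteq U$ with $1\le|S|\le q$, some $w\in U\setminus S$ has $\omega(S,w)<|S|$.
\item If $q\le7$, then $\E_v\,\omega(wv)<1$ for every $w\in U$.
\end{enumerate}
\end{lemma}

Note that for $q\le7$, part (i) says simply that $\E\,\lambda(M(uv))<1$.

\begin{proof}
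If $\rho$ is the remainder of $n$ modulo $q$, then
\begin{equation}\label{turan}
\ex(n,K_r)=\Bigl(1-\frac1q\Bigr)\frac{n^2}2-\frac{\rho(q-\rho)}{2q}.
\end{equation}
Suppose that $q\le7$. The last fraction is less than $1$, so every $G_c$ has more than $(1-\frac1q)\frac{n^2}2$ edges. Hence $\Phi=\max_{\lambda\in\Lambda}\E\,\lambda(M(uv))$ is less than $1$ for the uniform distribution. Choose a distribution minimizing $\Phi$; it satisfies (i). If (iii) failed at $w$, then lowering the probability of $w$ by $\delta$ and rescaling would give a value at most $(\Phi-2\delta+q\delta^2)/(1-\delta)^2$, which is less than $\Phi$ for small $\delta>0$. So (iii) holds. Averaging gives $w\in U$ with $\omega(S,w)<|S|$, and $w\notin S$ since a loop has weight $q$.

Suppose that $q\ge8$. Let $h(n)=\binom n2-\ex(n,K_r)$, so that $h(n+1)-h(n)=\lfloor n/q\rfloor$. Choose a minimal set $U\subseteq V$ such that, for every $\lambda\in\Lambda$, the sum of $\lambda(M(e))$ over the two-element subsets $e$ of $U$ is less than $q\,h(|U|)$. The set $V$ has this property. Let $p=|U|$, which exceeds $q$, and take the uniform distribution on $U$. By (\ref{turan}),
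\[
2q\,h(p)\le p^2-qp+q^2/4\le p^2-\tfrac34qp,
\]
which gives (i). Now let $S\subseteq U$ have size $j$. By minimality, $U\setminus S$ violates our condition for some $\lambda$. Therefore
\[
\sum_{w\in U\setminus S}\omega(S,w)<q\bigl(h(p)-h(p-j)\bigr)=q\sum_{i=0}^{j-1}\Bigl\lfloor\frac{p-j+i}q\Bigr\rfloor\le j(p-j).
\]
The last inequality holds because the terms with $0\le i<q$ are nondecreasing and add up to $p-j$. This proves (ii).
\end{proof}

From now on all random vertices are independent and have this distribution. We call an application of (ii) to a set of size $i$ \emph{step $i$}. It creates $i$ new pairs, and
\begin{equation}\label{step}
\text{fewer than $i/\omega(t)$ of these pairs miss any given set of $t$ colours.}
\end{equation}
This controls the large sets of colours. To control the small ones we need a good set to start from. A \emph{weighting} is a symmetric function $a:V\times V\to[0,1]$ that vanishes on loops. For a weighting $a$ we always write $y=\E[1-a(uv)]$.

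\begin{lemma}\label{start}
Let $s\ge4$ and $N=\binom s2$. Put $t_0=3$ if $s=4$, and $t_0=\lfloor3N/5\rfloor-1$ if $s\ge5$. Let $a$ be a weighting with values in $\{0,\frac1s,1\}$, and define $F\in\mathbb R^k$ by $F_c=\E[a(uv)\mathbf 1_{c\in M(uv)}]$. If $\|F\|+Ny/2<1$, then there is a set $S\subseteq U$ of size $s$ such that
\begin{enumerate}[(a)]
\item no pair in $S$ has weight $0$, and the pairs of weight $\frac1s$ form a matching;
\item the average of $\kappa(e,f)$ over disjoint pairs $e,f$ in $S$ is less than $1$;
\item every set $I$ of colours is met by at least $\min\{|I|,t_0\}$ pairs in $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a sequence $T$ of vertices let $P(T)$ be the product of the weights of its pairs, and let $z_j$ be the mean of $P$ on random sequences of length $j$. Thus $z_1=1$ and $z_2=1-y$. Keep each pair $wv$ with $w\in T$ independently with probability $a(wv)$, and let $\beta(T,v)$ be the probability that at least two of them are not kept. If $T$ has length $j\ge2$, then
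\[
\sum_{u\in T}\ \prod_{w\in T-u}a(wv)=(j-1)\prod_{w\in T}a(wv)+1-\beta(T,v).
\]
Multiply by $P(T)$ and take expectations. By Cauchy--Schwarz the left side becomes at least $jz_j^2/z_{j-1}$, so
\[
(j-1)z_{j+1}-\E[P(T)\beta(T,v)]\ge z_j\,(jz_j/z_{j-1}-1).
\]
Since $y<2/N\le1/(s-1)$, induction gives $z_{j+1}/z_j\ge1-jy>0$ for $j<s$. The case $j=s-1$ then shows that the function
\[
Q(S)=P(S)-\frac1{s(s-2)}\sum_{v\in S}P(S-v)\,\beta(S-v,v)
\]
on sequences of length $s$ satisfies
\[
\E\,Q\ge\prod_{j=1}^{s-1}(1-jy)\ge(1-Ny/2)^2>\|F\|^2.
\]
The middle step uses Bernoulli's inequality $1-jy\ge(1-Ny/2)^{2j/N}$.

Let $\bar\kappa(S)$ be the average in (b). Disjoint pairs $e,f$ of a random sequence are independent, so $\E[P\bar\kappa]\le\E[a(e)a(f)\kappa(e,f)]=\|F\|^2$. Hence some $S$ in $U$ has $Q(S)>P(S)\bar\kappa(S)$. As $Q\le P$, we get $P(S)>0$ and $\bar\kappa(S)<1$; in particular the vertices of $S$ are distinct. If two pairs of weight $\frac1s$ met at $v$, then $P(S)\le P(S-v)/s^2$ and $\beta(S-v,v)\ge(1-\frac1s)^2$, which would give $Q(S)\le0$. This proves (a) and (b).

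For (c) we may assume that $|I|=t\le t_0$. Suppose that $\ell$ pairs in $S$ miss $I$. By (b), the proportion $\theta$ of choices of disjoint $e,f$ in which both miss $I$ is less than $1/t$. A graph with four vertices and $i$ edges has at least $i-3$ pairs of disjoint edges. Averaging over sets of four vertices gives $\theta\ge2\ell/N-1$. So $N-\ell>\frac N2(1-\frac1t)$, which is at least $t-1$ if $t\le N/2$.

It remains to treat $s\ge5$ and $N/2<t\le t_0$. A graph with five vertices and $i$ edges has at least $\frac32(i-4)$ pairs of disjoint edges: for $i\ge6$ the preceding bound gives $3i-15$, and for $i=5$ there are at least two by inspection. Averaging gives $\theta\ge\ell/N-\frac25$, so $N-\ell>\frac35N-2\ge t-1$.
\end{proof}

We bound $\|F\|$ by writing it as $\xi\cdot F$ for a nonnegative unit vector $\xi$, and choosing $\lambda\in\Lambda$ to suit $\xi$. This already handles all but three values of $r$.

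\begin{proof}[Proof of Theorem~\ref{main} for $r=6$ and $r\ge8$]
Let $s$ be the largest integer for which $N=\binom s2\le3q/2$, and let $t_0$ be as in Lemma~\ref{start}. Put $g=1$ if $q\le9$, and $g=\lfloor s/2\rfloor$ otherwise.

\begin{claim}
There are a number $0<\mu\le\frac14$ and integers $d\le d'$ such that, with $A=q-k\mu$,
\begin{gather}
4A\mu\ge1,\qquad \mu(t_0+1)\ge1,\qquad \mu(k-N+1)\ge q/2,\label{c1}\\
\mu(k-d)\ge\frac N2,\qquad \mu(k-d')\ge\frac{Ns}{2(s+1)},\label{c2}\\
g+A\le(1-\mu)(d+1),\qquad N-t_0+A\le(1-\mu)(d'+1).\label{c3}
\end{gather}
\end{claim}

\begin{proof}[Proof of Claim 1]
For $q\le9$ use the following table.
\[
\begin{array}{c|cccc|cccc}
q&k&s&N&t_0&\mu&A&d&d'\\\hline
5&15&4&6&3&1/4&5/4&3&5\\
7&28&5&10&5&1/5&7/5&3&7\\
8&36&5&10&5&1/6&2&6&9\\
9&45&5&10&5&1/6&3/2&9&9
\end{array}
\]
For $q\ge10$ take $\mu=\frac5{3(q+1)}$, $d=\lfloor k/10\rfloor$ and $d'=\max\{d,N-3\}$. Then $A=q/6$, $s\ge6$ and $N\mu<5/2$. Maximality of $s$ gives $q<s(s+1)/3$, so either $N=15$ and $q\le13$, or $N\ge q+3$. In both cases $\lfloor3N/5\rfloor\ge\frac35(q+1)$, and (\ref{c1}) follows. Next, $\mu(k-d)\ge3q/4\ge N/2$ and
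\[
\mu(k-N+3)\ge\frac{5q}6-\frac52+\frac{15}{2(q+1)}\ge\frac{3q}4-\frac{15}{14}\ge\frac N2-\frac N{2(s+1)},
\]
which gives (\ref{c2}). Since $s\le3q/5$, we have $g+A\le\frac{7q}{15}\le\frac k{10}-\frac q{12}\le(1-\mu)(d+1)$. Finally $A+(N-2)\mu<\frac N6+\frac52\le\frac35N-4\le t_0-2$, which gives the second part of (\ref{c3}).
\end{proof}

Let $\Lambda$ consist of the vectors in $[\mu,1]^k$ with sum $q$. Then $\omega(t)\ge\max\{\mu t,\,q-k+t\}$. Give a pair that lies in exactly $j$ of the graphs the weight $0$ if $j\le d$, the weight $\frac1s$ if $d<j\le d'$, and the weight $1$ otherwise. By (\ref{c2}), each pair satisfies $\frac N2(1-a)\le\mu m(1-a^2)$.

Let $\xi$ be a nonnegative unit vector with $\xi\cdot F=\|F\|$. As $A+k\mu=q$, there is $\lambda\in\Lambda$ with $\lambda_c\ge\min\{1,\mu+A\xi_c^2\}$ for all $c$. Since $4A\mu\ge1$, we have $\lambda_c\ge a\xi_c+\mu(1-a^2)$ for all $a\in[0,1]$. Thus each pair satisfies
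\[
a\,\xi(M)+\tfrac N2(1-a)\le\lambda(M).
\]
For loops the left side is $N/2\le\sigma$. So Lemma~\ref{reduce}(i) gives $\|F\|+Ny/2<1$. Take $S$ from Lemma~\ref{start} and extend it to $r$ vertices by steps $s,\dots,q$, which create $k-N$ new pairs.

We check Observation~\ref{hall} for a set $I$ of $t$ colours. If $t\le t_0$, then $t$ pairs in $S$ meet $I$. So let $t>t_0$, in which case at most $N-t_0$ pairs in $S$ miss $I$.

If $t\le k-N$, then $t$ lies between $1/\mu$ and $k-N$. By (\ref{step}), the number of new pairs missing $I$ is less than
\[
\frac{k-N}{\mu t}\le k-N+\frac1\mu-t\le k-N+t_0+1-t.
\]
So at most $k-t$ pairs miss $I$ in all.

Otherwise $t=k-j$ with $j<N$, and $\omega(t)\ge q/2$ by (\ref{c1}). Step $i$ creates at most one pair missing $I$, and none unless $i>\omega(t)$. So at most $\min\{j,\lceil A+j\mu\rceil\}$ new pairs miss $I$. If $j\le d$, no pair in $S$ misses $I$. If $d<j\le d'$, the pairs in $S$ missing $I$ form a matching, and there are at most $g$ of them. (For $q\le9$, two such pairs would contradict Lemma~\ref{start}(b), since $t\ge3$ when $s=4$ and $t\ge15$ when $s=5$.) If $j>d'$, there are at most $N-t_0$. By (\ref{c3}), the total is at most $j$ in each case.
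\end{proof}

For $r=7$ a starting set of four vertices falls short by one pair, which we find separately.

\begin{proof}[Proof of Theorem~\ref{main} for $r=7$]
Here $q=6$ and $k=21$. Put $\mu=0.235$, and let $\Lambda$ consist of the vectors in $[\mu,1]^{21}$ with sum $6$ in which any two coordinates add up to at most $\sqrt2$. Then $\omega(t)\ge\mu t$, $\omega(19)\ge6-\sqrt2$ and $\omega(20)\ge5$.

Every nonnegative unit vector $\xi$ is dominated by a member of $\Lambda$. Indeed, $\sum_c\max\{\xi_c,\mu\}\le21\mu+\frac1{4\mu}<6$, so $\lambda_c=\max\{\xi_c,\tau\}$ has sum $6$ for some $\tau\in[\mu,\frac27]$, and this $\lambda$ lies in $\Lambda$. Give weight $1$ to pairs with $m\le12$ and weight $0$ to the others. Since $13\mu>3$, Lemma~\ref{reduce}(i) gives $\|F\|+3y<1$. Take $S$ from Lemma~\ref{start} with $s=4$.

Let $X=\{v\in U:\omega(S,v)<6-\sqrt2\}$, and let $J(v)=\bigcap_{u\in S}M(uv)$. For $v\in X$, the four values $m(uv)$ with $u\in S$ are at most $18$ and have sum at most $19$. In particular $|J(v)|\le4$. If some $v\in X$ has $|J(v)|\le3$, add it to $S$ and then add a vertex $w$ by step $5$.

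Suppose instead that $|J(v)|=4$ for all $v\in X$. Then $\omega(S,v)\ge16\mu$ on $X$, while $\E\,\omega(S,v)<4$ by Lemma~\ref{reduce}(iii). Hence
\[
\Prob(X)>\frac{2-\sqrt2}{6-\sqrt2-16\mu}>0.709>\frac1{\sqrt2}.
\]
We claim that there are $v,w\in X$ with $m(vw)\le18$ and $|J(v)\cap J(w)\cap M(vw)|\le3$. Suppose not. Then $m(vw)\ge19$ whenever $v,w\in X$ and $J(v)\ne J(w)$. For fixed $v$, Lemma~\ref{reduce}(iii) shows that $m(vw)\ge19$ has probability less than $\frac14$. So if $J$ took two values on $X$, we would have $\Prob(X)<\frac12$. Thus $J$ has a single value $I$ on $X$, and every pair in $X$ misses $I$ or has $m\ge19$. Choose $\lambda\in\Lambda$ with $\lambda_c\ge\frac12$ on $I$. Then $\E\,\lambda(M(uv))\ge2\,\Prob(X)^2>1$, a contradiction. So such $v,w$ exist, and we add them to $S$. Note that the four values $m(uw)$ with $u\in S$ are at least $4$ and have sum at most $19$.

In both cases finish with step $6$, and consider a set $I$ of $t$ colours. At least $\min\{t,3\}$ pairs in $S$ meet $I$, and if $t=4$ then so does a pair containing $v$ or $w$. This deals with $t\le4$. For $t\ge5$, at most three pairs in $S$ miss $I$, and none do if $t\ge13$. The three added vertices contribute at most $\lfloor19/t\rfloor$, $\lfloor21/t\rfloor$ and $\lfloor25/t\rfloor$ pairs missing $I$, and they contribute none for $t\ge19$, $t\ge20$ and $t=21$ respectively. For $t=5,\dots,12$ the totals are at most $15,13,11,10,9,8,7,7$. For $13\le t\le18$ they are at most $3$, and for $t=19,20,21$ at most $2,1,0$. Observation~\ref{hall} applies.
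\end{proof}

The two smallest cases need a finer way of counting sequences of four vertices. Let $a$ be a weighting with values in $\{1,\frac34,\frac12,\frac5{18},0\}$. Given a sequence $K$ of four vertices, assign to its six pairs independent random values $\alpha(e)$ with means $a(e)$, as follows. If $a(e)\in\{0,\frac12,1\}$, then $\alpha(e)=a(e)$. If $a(e)=\frac34$, then $\alpha(e)$ is $1$ or $\frac12$ with equal probabilities. If $a(e)=\frac5{18}$, then $\alpha(e)$ is $\frac12$ with probability $\frac59$ and $0$ otherwise. Put $p(uv,w)=\max\{0,\alpha(uw)+\alpha(vw)-1\}$ and
\[
L=\sum_e\alpha(e)\Bigl(3p(e,w)p(e,x)-\tfrac12p(e,w)-\tfrac12p(e,x)\Bigr),
\]
where $e$ runs over the pairs of $K$ and $w,x$ are the two entries outside $e$. Let $\bar L(K)$ be the mean of $L$ over the values $\alpha$.

If no $\alpha(e)$ is $0$, then $L$ depends only on the graph $H$ of pairs with $\alpha(e)=\frac12$. Its values are as follows, where $P_j$ is the path on $j$ vertices and the \emph{paw} is a triangle with a pendant edge.
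\begin{equation}\label{table}
\begin{array}{c|ccccccccccc}
H&\emptyset&K_2&2K_2&P_3&P_4&C_4&K_3&K_{1,3}&\text{paw}&K_4-e&K_4\\\hline
L&12&6&3&2&5/8&1/2&0&-9/8&-7/8&-1/2&0
\end{array}
\end{equation}
In particular, $\max\{L,0\}$ does not increase when edges are added to $H$.

\begin{lemma}\label{four}
The function $\bar L$ has the following properties.
\begin{enumerate}[(a)]
\item If $y\le\frac13$, then $\E\,\bar L(K)\ge12(1-y)(1-2y)(1-3y)$ for a random sequence $K$.
\item $\bar L(K)\le12\prod_ea(e)$.
\item $L\le0$ whenever some $\alpha(e)=0$. Also $\bar L(K)\le0$ if three pairs of weight at most $\frac12$ form a star or a triangle.
\item If two adjacent pairs have weight $\frac5{18}$, then $\bar L(K)\le\frac15$. Moreover $\bar L(K)\le0$ unless one of them is disjoint from a pair of weight less than $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi(uv)$ be the mean of $p(uv,w)$ over a random $w$ and the values $\alpha$. By independence, $\E\,\bar L=6\,\E[a(uv)(3\pi(uv)^2-\pi(uv))]$. With $D(u)=\E_v\,a(uv)$ we have $\pi(uv)\ge D(u)+D(v)-1$, so
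\[
\E[a(uv)\pi(uv)]\ge2\,\E D^2-\E D\ge(1-y)(1-2y).
\]
Since $3\pi^2-\pi$ is convex, and increasing for $\pi\ge\frac16$, Jensen's inequality gives (a).

Suppose that $\alpha(wx)=0$, and let $e=uv$ be the opposite pair. Let $\Sigma_w$ be the sum of $\alpha(f)p(f,z)$ over the three pairs $f$ of the triangle $uvw$, where $z$ is the third vertex, and define $\Sigma_x$ likewise. Then
\begin{equation}\label{zero}
L=3\alpha(e)p(e,w)p(e,x)-\tfrac12(\Sigma_w+\Sigma_x).
\end{equation}
Here $\Sigma_w$ is $3$, $\frac32$ or $\frac12$ if the values on $uvw$ are $(1,1,1)$, $(1,1,\frac12)$ or $(1,\frac12,\frac12)$ in some order, and is $0$ otherwise. In every case $3\alpha(e)p(e,w)^2\le\Sigma_w$, so $L\le0$ by the AM--GM inequality. Together with (\ref{table}), this proves (c) and shows that $L\le12\prod_e\alpha(e)$ always holds. This gives (b).

For (d), condition on the values of the other four pairs. If these are all $1$, then by (\ref{table}) and (\ref{zero}) the value of $L$ is $2$, $-\frac34$ or $-\frac32$, according as none, one or both of our two pairs get the value $0$. The conditional mean is $(50-30-24)/81<0$. Otherwise $L>0$ requires that both pairs get the value $\frac12$ and that $H$ is $P_4$ or $C_4$. In this case one of them is disjoint from another edge of $H$, and the conditional mean is at most $\frac{25}{81}\cdot\frac58<\frac15$.
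\end{proof}

Below, a sum over $\{e,f\}$ runs over the three ways of splitting $K$ into two disjoint pairs.

\begin{proof}[Proof of Theorem~\ref{main} for $r=5$]
Let $\Lambda$ consist of the vectors in $\mathbb R^{10}$ with sum $4$ and all coordinates at least $\frac5{16}$. Let the weight $a$ be $1$ for $m\le5$, $\frac12$ for $m\in\{6,7\}$, $\frac5{18}$ for $m=8$, and $0$ for $m\ge9$. Define $F$ as in Lemma~\ref{start}. The constant vector in $\Lambda$ gives $\E\,m<\frac52$. Since $1-a\le m/9$, we get $y<\frac5{18}$.

Write $\|F\|=\xi\cdot F$ as before, and put $\lambda_c=\frac5{16}+\frac78\xi_c^2$, so that $\lambda\in\Lambda$. For $1\le m\le10$ and the corresponding weight $a$,
\[
0.96\lambda_c=0.3+0.84\xi_c^2\ge a\xi_c+0.3-\frac{a^2}{3.36}\ge a\xi_c+\frac{8(1-a)}{3m}.
\]
Summing over $c\in M(uv)$ and using Lemma~\ref{reduce}(i) gives $\|F\|<0.96-\frac83y$. The difference
\[
(1-y)(1-2y)(1-3y)-\bigl(0.96-\tfrac83y\bigr)^2=0.0784-0.88y+\tfrac{35}9y^2-6y^3
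\]
is decreasing in $y$ and positive at $y=\frac5{18}$. So Lemma~\ref{four}(a) gives $\E\,\bar L>12\|F\|^2$, and some sequence $K$ in $U$ satisfies
\[
\bar L(K)>4\sum_{\{e,f\}}\kappa(e,f)\,a(e)a(f).
\]
By Lemma~\ref{four}(b), $\sum_{\{e,f\}}\kappa(e,f)\le2$. By part (c), $K$ has no pair with $m\ge9$, and no three pairs with $m\ge6$ form a star or a triangle. No two adjacent pairs have $m=8$: by part (d) one of them would be disjoint from a pair with $m\ge6$, giving $\kappa\ge4$. So for $t=1,\dots,10$, a set of $t$ colours is missed by at most
\[
5,\,4,\,3,\,3,\,3,\,2,\,2,\,1,\,0,\,0
\]
pairs of $K$. By (\ref{step}), step $4$ adds at most $4,4,4,3,2,2,1,1,1,0$ such pairs. The totals are at most $10-t$, as required.
\end{proof}

For $r=4$ the sequence $K$ must be the rainbow clique itself. We first use the extension step to obtain one further linear inequality.

\begin{proof}[Proof of Theorem~\ref{main} for $r=4$]
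Suppose that there is no rainbow $K_4$. Let $\Lambda$ consist of the vectors in $[\frac38,1]^6$ with sum $3$. Then $\omega(t)\ge3t/8$, $\omega(5)\ge2$ and $\omega(6)=3$. Define the weight $a$ and a function $\zeta$ by
\[
\begin{array}{c|ccccccc}
m&0&1&2&3&4&5&6\\\hline
a&1&1&1&3/4&1/2&5/18&0\\
\zeta&0&0&1/4&13/8&3&4&5
\end{array}
\]

\begin{claim}
$\E\,\zeta\le\E\,m-1$. Consequently $y<\frac15$.
\end{claim}

\begin{proof}[Proof of Claim 2]
For $u\in U$ let $p_j(u)$ be the probability that $m(ux)=j$ for a random $x$. The first assertion follows by averaging, once we show that
\begin{equation}\label{local}
p_0(u)\le\tfrac34p_2(u)+\tfrac38p_3(u).
\end{equation}
We may assume that $m(uv)=0$ for some $v\in U$. Then every $x\in U$ satisfies
\begin{equation}\label{dich}
\max\{m(ux),m(vx)\}\ge5\qquad\text{or}\qquad\min\{m(ux),m(vx)\}\ge2.
\end{equation}
Indeed, otherwise a set of $t=1,\dots,6$ colours is missed by at most $2,1,1,1,0,0$ pairs of the triangle $uvx$. Step $3$ adds at most $3,3,2,1,1,0$ such pairs, and so produces a rainbow $K_4$.

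Choose $w$ by step $2$ from $\{u,v\}$. By (\ref{dich}), the numbers $m(uw)$ and $m(vw)$ are $2,2$ or $2,3$ in some order. For each $x\in U$, some set of $t$ colours is missed by at least $7-t$ pairs of $u,v,w,x$, and $t\ge2$ since $m(uv)=0$. Considering the cases $t\le4$, $t=5$ and $t=6$, we see that among $m(ux),m(vx),m(wx)$ either all three are at least $2$, or two are at least $5$, or one equals $6$.

Let $W(x)=2\omega(ux)+3\omega(vx)+\omega(wx)$. In the first case $W(x)\ge2\omega(ux)+3$. In the other two cases $W(x)\ge6$; here we use (\ref{dich}) when $m(wx)=6$. If $m(ux)=0$, then $m(vx)\ge5$ by (\ref{dich}), and either $m(vx)=6$ or $m(wx)\ge5$, so $W(x)\ge8$. Hence
\[
\E\,W\ge6+2p_0(u)-\tfrac32p_2(u)-\tfrac34p_3(u).
\]
Lemma~\ref{reduce}(iii) gives $\E\,W<6$, which proves (\ref{local}). Finally, the constant vector in $\Lambda$ gives $\E\,m<2$, so $5y\le\E\,\zeta<1$.
\end{proof}

This time we define $F_c=\E[a(uv)^2\,\mathbf 1_{c\in M(uv)}]$.

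\begin{claim}
$\|F\|+3y<1$.
\end{claim}

\begin{proof}[Proof of Claim 3]
Write $\|F\|=\xi\cdot F$ with $\xi$ a nonnegative unit vector, and assume that $\xi_1$ is its largest coordinate. Put $\nu=\frac1{10}$ if $\xi_1\le\frac56$, and $\nu=\frac15$ otherwise. For $0\le z\le1$ define
\begin{align*}
\phi(z)&=\max\bigl\{z,\ \ \tfrac9{16}z+\tfrac14-\tfrac{13}{24}\nu,\ \ \tfrac14z+\tfrac38-\tfrac34\nu,\ \ \tfrac38-\tfrac58\nu\bigr\},\\
\psi(z)&=\min\bigl\{1,\ \ \tfrac56+\nu-0.173\sqrt{1-z^2}\bigr\}.
\end{align*}
We show that there is a vector $\gamma$ with sum $3-3\nu$ and with $\phi(\xi_c)\le\gamma_c\le\psi(\xi_c)$ for all $c$.

The last three terms in $\phi$ are less than $0.76$, and $\psi>0.76$. The function $z+0.173\sqrt{1-z^2}$ is at most $1.015$ on $[0,1]$ and at most $\frac56+0.096$ on $[0,\frac56]$. So $\phi(\xi_c)\le\psi(\xi_c)$ and $\sum_c\psi(\xi_c)>3$. It remains to check that $\sum_c\phi(\xi_c)\le3-3\nu$. We use the inequality $bz\le Cz^2+\frac{b^2}{4C}$.

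If $\nu=\frac15$, then $\phi(\xi_1)=\xi_1$ and $\phi(z)\le z^2+\frac14$ for all $z$. The sum is at most $\xi_1+1-\xi_1^2+\frac54<2.4$. If $\nu=\frac1{10}$, let $j$ be the number of colours with $\phi(\xi_c)=\xi_c$. When $j\le2$, bound these $j$ terms by $\frac34\xi_c^2+\frac13$ and the others by $\frac34\xi_c^2+\frac{77}{240}$. The sum is at most $\frac34+\frac23+\frac{77}{60}=2.7$. When $j\ge3$, use $\xi_c^2+\frac14$ and $\xi_c^2+0.316$ instead. The sum is at most $1+0.75+0.948<2.7$. So $\gamma$ exists.

Every pair now satisfies
\begin{equation}\label{dual}
a^2\xi(M)+3(1-a)\le\gamma(M)+\nu\zeta.
\end{equation}
For $m\le2$, $m=3$ and $m=4$ this follows from the first, second and third terms of $\phi$. For $m=6$ it reads $3\le3+2\nu$. For $M=[6]\setminus\{c\}$ it reads $\gamma_c\le\frac56+\nu-\frac{25}{324}\xi(M)$, which holds because $\xi(M)\le\sqrt{5(1-\xi_c^2)}$ and $\frac{25}{324}\sqrt5<0.173$.

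Since $\frac38-\frac58\nu\le\gamma_c\le1$, the vector $\lambda_c=(\gamma_c+\nu)/(1+\nu)$ belongs to $\Lambda$. Taking expectations in (\ref{dual}), and using Claim 2 and Lemma~\ref{reduce}(i), we obtain
\[
\|F\|+3y\le(1+\nu)\,\E\,\lambda(M)-\nu\,\E\,m+\nu\,\E\,\zeta<1.\qedhere
\]
\end{proof}

\begin{claim}
Every sequence $K$ of four vertices satisfies $\bar L(K)\le B(K)$, where
\[
B(K)=\sum_{\{e,f\}}\Bigl(4\kappa(e,f)\,a(e)^2a(f)^2+3(1-a(e))(1-a(f))\Bigr).
\]
\end{claim}

\begin{proof}[Proof of Claim 4]
By Lemma~\ref{four}(c) we may assume that no pair of $K$ has $m=6$. By Observation~\ref{hall}, there are $t\le5$ and a graph $R$ formed by $7-t$ pairs of $K$ that all miss the same $t$ colours. Let $x_1,x_2,x_3$ be the three products $a(e)a(f)$, so that $\bar L\le12x_1x_2x_3$.

If $t=1$, then $B\ge4(x_1^2+x_2^2+x_3^2)\ge12x_1x_2x_3$. If $t=2$, or if $t=3$ and $R=C_4$, then $R$ contains two of the three matchings, say the first two, and $B\ge8(x_1^2+x_2^2)\ge12x_1x_2x_3$.

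If $t=4$, then either $R$ is a star or a triangle and $\bar L\le0$, or $R$ is a path and $\bar L\le\frac58<\frac34\le B$.

Let $t=5$. If the two pairs of $R$ are disjoint, then $\bar L\le12(\frac5{18})^2<3(\frac{13}{18})^2\le B$. If they are adjacent, then by Lemma~\ref{four}(d) either $\bar L\le0$, or $\bar L\le\frac15<3\cdot\frac{13}{18}\cdot\frac14\le B$.

In the remaining case $t=3$ and $R$ is a paw. Let $e,f$ be its two disjoint pairs. Each of its other two pairs gets $\alpha=1$ with probability at most $\frac12$. Condition on $\alpha(e)$ and $\alpha(f)$, and use (\ref{table}) and Lemma~\ref{four}(c). The conditional mean of $L$ is at most
\[
\tfrac14(12+6+6+2)=\tfrac{13}2,\qquad\tfrac14(6+2+2+0)=\tfrac52,\qquad\tfrac14\bigl(3+\tfrac58+\tfrac58+0\bigr)=\tfrac{17}{16}
\]
when $\{\alpha(e),\alpha(f)\}$ is $\{1\}$, $\{1,\frac12\}$, $\{\frac12\}$ respectively, and is at most $0$ otherwise. The term of $B$ for $\{e,f\}$, in which $\kappa(e,f)\ge3$, now suffices:
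\[
\begin{array}{c|cccc}
m(e),\,m(f)&3,3&3,4&3,5&\text{both at least }4\\\hline
\bar L\le&3.15&1.79&0.99&1.07\\
B\ge&3.98&2.06&1.06&1.31
\end{array}
\]
This proves the claim.
\end{proof}

Disjoint pairs of a random sequence are independent, so $\E\,B=12(\|F\|^2+\frac34y^2)$. By Claims 2 and 3,
\[
\|F\|^2+\tfrac34y^2<(1-3y)^2+2y^2(1-3y)=(1-y)(1-2y)(1-3y).
\]
Lemma~\ref{four}(a) now gives $\E\,B<\E\,\bar L$, contradicting Claim 4.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADGMS} R.~Aharoni, M.~DeVos, S.~Gonz\'alez Hermosillo de la Maza, A.~Montejano and R.~\v{S}\'amal, \emph{A rainbow version of Mantel's Theorem}, Advances in Combinatorics 2020:2; arXiv:1812.11872.

\bibitem{AGPR} S.~Antoniuk, A.~Grzesik, M.~Prorok and A.~Ruci\'nski, \emph{Rainbow Tur\'an numbers for paths of length four}, arXiv:2608.25079.

\bibitem{BG} S.~Babi\'nski and A.~Grzesik, \emph{Graphs without a rainbow path of length 3}, arXiv:2211.02308.

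\bibitem{DM} A.~Diwan and D.~Mubayi, \emph{Tur\'an's theorem with colors}, manuscript, 2006.

\bibitem{FMR} V.~Falgas-Ravry, K.~Markstr\"om and E.~R\"aty, \emph{Rainbow variations on a theme by Mantel: extremal problems for Gallai colouring templates}, Combinatorica 44 (2024); arXiv:2212.07180.

\bibitem{IKLS} S.~Im, J.~Kim, H.~Lee and H.~Seo, \emph{On rainbow Tur\'an densities of trees}, arXiv:2312.15956.

\bibitem{KSSV} P.~Keevash, M.~Saks, B.~Sudakov and J.~Verstra\"ete, \emph{Multicolour Tur\'an problems}, Adv. in Appl. Math. 33 (2004), 238--262.

\bibitem{MM} J.~W.~Moon and L.~Moser, \emph{On a problem of Tur\'an}, Magyar Tud. Akad. Mat. Kutat\'o Int. K\"ozl. 7 (1962), 283--286.

\bibitem{MS} T.~S.~Motzkin and E.~G.~Straus, \emph{Maxima for graphs and a new proof of a theorem of Tur\'an}, Canad. J. Math. 17 (1965), 533--540.

\bibitem{survey} W.~Sun, G.~Wang and L.~Wei, \emph{Transversal structures in graph systems: a survey}, arXiv:2412.01121.

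\bibitem{Turan} P.~Tur\'an, \emph{On an extremal problem in graph theory} (in Hungarian), Mat. Fiz. Lapok 48 (1941), 436--452.

\end{thebibliography}

\end{document}
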